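\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\dbar}{\overline\partial}
\newcommand{\C}{\mathbb C}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\begin{document}

\title[Eigenvalue growth and finite maps]{The $\dbar$-Neumann Laplacian, finite holomorphic maps, and the exact growth of eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exact order of growth of the eigenvalues of the $\dbar$-Neumann Laplacian, in all dimensions, on real analytic domains that are locally preimages of convex domains of finite type under finite holomorphic maps. This class includes Kohn's special domains. The counting function on $(0,q)$-forms with values in $E^k$ is comparable to $\lambda^\alpha(\log\lambda)^\beta$, with $\alpha$ rational, as soon as $\lambda$ exceeds a fixed multiple of $k+1$. We also show that on these domains the best order of subellipticity for $(0,1)$-forms is attained.
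\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Weyl's law counts the eigenvalues of an elliptic boundary problem by a volume in phase space. For scalar subelliptic operators, Fefferman and Phong obtained a substitute, accurate up to constant factors, in terms of non-isotropic balls (see \cite{Fe}). The $\dbar$-Neumann problem is a non-coercive system, and much less is known about it. M\'etivier \cite{Me} found its eigenvalue asymptotics on strictly pseudoconvex domains. For recent semi-classical results on manifolds with boundary, see \cite{HMZ}.

The study of degenerate Levi forms was begun by Fu \cite{Fu}, who proved that a smooth bounded pseudoconvex domain in $\C^2$ has finite type exactly when its eigenvalue counting function grows polynomially. Fu and Jacobowitz \cite{FJ} extended this to high powers of a line bundle over a complex surface. Their bounds are not sharp, and they proposed optimal rates on heuristic grounds. In higher dimensions a subelliptic estimate gives a one-sided polynomial bound (see, e.g., \cite{Sa}), but not the true rate.

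Our purpose is to find the true rate, in every dimension, for the following class.

\begin{definition}
Let $X$ be a complex manifold of dimension $n\ge2$. A domain $\Omega\subset\subset X$ is \emph{finitely convexifiable} if near each $p\in b\Omega$ it has a defining function $r=\rho\circ F$, with $dr\ne0$, where
\begin{enumerate}
\item $F$ is a holomorphic map into some $\C^\nu$ and $p$ is an isolated point of $F^{-1}(0)$;
\item $\rho$ is real analytic and convex near $0$, and does not vanish identically on any complex line through $0$.
\end{enumerate}
\end{definition}

Bounded real analytic domains that are convex or strictly pseudoconvex belong to this class. More importantly, it contains the domains given locally by
\begin{equation}\label{eq:special}
\Re z_n+\sum_j|f_j(z_1,\dots,z_{n-1})|^2<0,
\end{equation}
where the $f_j$ are finitely many holomorphic functions with an isolated common zero. These are Kohn's special domains \cite{K}, the standard testing ground for finite type in higher dimensions. The eigenvalues of their Levi forms need not be comparable, their Bergman kernels can have logarithmic factors \cite{He}, and their type does not determine the order of subellipticity \cite{CD}.

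Fix a hermitian metric on $X$, a hermitian holomorphic line bundle $E$ near $\overline\Omega$, and $1\le q\le n-1$. Let $N_k(\lambda)$ count the eigenvalues $\le\lambda$ of the $\dbar$-Neumann Laplacian on $(0,q)$-forms with values in $E^k$. Our main result is:

\begin{theorem}\label{th:main}
Let $\Omega$ be finitely convexifiable. There are a rational number $\alpha\ge n$ and an integer $\beta\ge0$, depending only on $\Omega$ and $q$, and a constant $C>1$ such that
\[
C^{-1}\lambda^\alpha(\log\lambda)^\beta\le N_k(\lambda)\le C\lambda^\alpha(\log\lambda)^\beta
\]
for all $k\ge0$ and $\lambda\ge C(k+1)$.
\end{theorem}

The case $k=0$ is the ordinary $\dbar$-Neumann problem. Taking $\lambda$ to be a large multiple of $k$ gives the exact order of the quantity studied in \cite{FJ}.

The exponents come from a geometric formula. Cover $b\Omega$ by finitely many small coordinate balls $U$, each with its own $F$ and $\rho$. Let $\Sigma$ be a small piece of $\{\rho=0\}$ around $0$, and let $\sigma$ denote surface measure. Define a \emph{box} $R(a,\delta)=a+P(a,\delta)$ in $\C^\nu$ by
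\[
P(a,\delta)=\{v\mid \rho(a+\xi v)\le\rho(a)+\delta\ \text{ for all }\xi\in\C,\ |\xi|\le1\},
\]
and put $S(a,\delta)=\sigma(R(a,\delta)\cap\{\rho=0\})$. Fix $0<\theta<1$. For $c\in b\Omega\cap U$ and $\tau>0$, call a box $R$ \emph{wide for $(c,\tau)$} if some coordinate projection of $B(c,2\tau)\cap F^{-1}(R)$ to $\C^q$ contains a ball of radius $\theta\tau$. Let $\delta_{c,\tau}(a)$ be the infimum of the $\delta$ for which $R(a,\delta)$ is wide, and set
\[
I(c,\tau)=\int_\Sigma\frac{d\sigma(a)}{S(a,\delta_{c,\tau}(a))},\qquad
W(\tau)=\tau^{-2n}+\tau^{1-2n}\sum_U\int_{b\Omega\cap U}I(c,\tau)\,d\sigma(c).
\]

\begin{theorem}\label{th:formula}
Let $\Omega$ be finitely convexifiable and let $\theta$ be sufficiently small. Then $N_k(\lambda)$ is comparable to $W(\lambda^{-1/2})$, uniformly for $k\ge 0$ and $\lambda\ge C(k+1)$.
\end{theorem}

The same construction yields the endpoint subelliptic estimate. Take $q=1$, and let $T(\delta)$ be the supremum of the small $\tau$ such that, in one of the charts, some $R(a,\delta)$ with $a\in\Sigma$ is wide for some $(c,\tau)$.

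\begin{theorem}\label{th:sub}
Let $\Omega$ be finitely convexifiable and let $\theta$ be sufficiently small. Then $T(\delta)$ is comparable to $\delta^{\varepsilon_0}$ for a rational $\varepsilon_0>0$. A subelliptic estimate of order $\varepsilon$ for $(0,1)$-forms holds at every point of $b\Omega$ if and only if $\varepsilon\le\varepsilon_0$.
\end{theorem}

For convex domains the sharp order is due to McNeal \cite{Mc1}. For \eqref{eq:special}, effective lower bounds were given by Siu \cite{Siu} and, in triangular cases, by Catlin--Cho \cite{CC} and Catlin--D'Angelo \cite{CD}. We do not treat arbitrary pseudoconvex domains of finite type: our method needs holomorphic support functions. Nor do we prove that $N_k(\lambda)/(\lambda^\alpha(\log\lambda)^\beta)$ has a limit.

The main idea is to make all coverings in the target of $F$, where convexity is available. The preimage of a box can be far from a polydisc, but at the scale $\tau=\lambda^{-1/2}$ it is essentially a polynomial polyhedron of bounded degree. We show that such a polyhedron carries a bounded number of low energy states. Moreover, it admits either a bounded weight with large hessian or a chart of uniform size with $q$ long directions. The weight excludes low energy states, and the chart produces one.

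Section~\ref{sec:prelim} collects the known results that we use. Boxes and polyhedra are studied in Sections~\ref{sec:boxes} and~\ref{sec:poly}. The three theorems are proved in Section~\ref{sec:count}.

\section{Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ if $A\le CB$ with $C$ independent of $k$, $\lambda$, $\tau$, $\delta$ and the points and forms involved, and $A\approx B$ if $A\lesssim B\lesssim A$.

\subsection{The $\dbar$-Neumann Laplacian}
Let $Q_k(v)=\|\dbar v\|^2+\|\dbar^*v\|^2$ be the closed form that defines the Laplacian on $(0,q)$-forms with values in $E^k$, and put
\[
\widetilde Q_k(v)=Q_k(v)+(k+1)\|v\|^2.
\]
Let $\mu_q(u)$ be the $q$-th smallest eigenvalue of the complex hessian of $u$ in local coordinates. Since $\Omega$ is pseudoconvex, the Morrey--Kohn--H\"ormander inequality \cite[\S3.1]{Ho} gives
\begin{equation}\label{eq:basic}
\|\overline\nabla v\|^2\lesssim\widetilde Q_k(v),\qquad \int_\Omega\mu_q(u)|v|^2\,dV\lesssim\widetilde Q_k(v).
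\end{equation}
Here $\overline\nabla$ is the $(0,1)$-part of the covariant derivative. In the second estimate $v$ is supported in a coordinate ball $B$, and $u$ is smooth and plurisubharmonic on $\overline\Omega\cap B$ with $0\le u\le1$. As in \cite{C87}, one obtains it by using a small multiple of $e^u$ as an additional weight.

Near any point $c$, the bundle $E$ has a holomorphic frame with weight $O(|z-c|^2)$. If $k\tau^2\le1$, we use this frame on balls of radius $O(\tau)$ about $c$. The norms there are then uniformly comparable to unweighted Euclidean norms.

\subsection{The $L^2$-existence theorem}
Let $D\subset\C^n$ be pseudoconvex, and let $\varphi$ be plurisubharmonic with $i\partial\dbar\varphi\ge\Theta$ for a K\"ahler form $\Theta$. If $g$ is a $\dbar$-closed $(0,1)$-form, then $\dbar u=g$ has a solution with
\begin{equation}\label{eq:L2}
\int_D|u|^2e^{-\varphi}\,dV\le\int_D|g|_\Theta^2e^{-\varphi}\,dV,
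\end{equation}
provided the right side is finite \cite{Ho,De}.

\subsection{Subanalytic integrals}
Subanalytic will mean globally subanalytic. This class of functions is closed under algebraic operations, and under suprema and infima over subanalytic families. A positive subanalytic function of $\tau$ is asymptotic to a multiple of a rational power of $\tau$ as $\tau\to0^+$.

By \cite{CLR}, if $f(x,\tau)$ is subanalytic and integrable in $x$, then $\int f(x,\tau)\,dx$ is a polynomial in subanalytic functions of $\tau$ and their logarithms. Suppose that the integral is positive. Expanding in Puiseux series, we obtain
\begin{equation}\label{eq:CLR}
\int f(x,\tau)\,dx\approx\tau^{a}|\log\tau|^{b}\quad(\tau\to0^+),\qquad a\in\mathbb Q,\quad b\in\mathbb Z_{\ge0}.
\end{equation}

\section{Boxes and the finite type condition}\label{sec:boxes}

We work in one chart and restrict $\rho$ to a closed ball $V$ about $0$. The set $\Sigma$ is the part of $\{\rho=0\}$ in a much smaller ball, and $F$ maps a neighborhood of $\overline U$ into a ball that is much smaller still. Let $\|\cdot\|_{a,\delta}$ be the norm with unit ball $P(a,\delta)$, and write $R_t(a,\delta)=a+tP(a,\delta)$. Only finitely many values of $t$ will occur.

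The following facts are essentially known \cite{BNW,Fr,Mc2}.

\begin{lemma}\label{lm:box}
Let $t\ge1$. For $a$ near $0$ and small $\delta$, the following hold.
\begin{enumerate}
\item[(a)] For some integer $M$, $\delta^{-1/M}|v|\lesssim\|v\|_{a,\delta}\lesssim\delta^{-1}|v|$. If $\|v\|_{a,\delta}\le1$, then $|\rho(a+v)-\rho(a)|\le\delta\|v\|_{a,\delta}$. Moreover,
\[
P(a,\delta)\subset P(a,t\delta)\subset tP(a,\delta)\subset P(a,C_t\delta).
\]
\item[(b)] If $b\in R_t(a,\delta)$, then $\|\cdot\|_{b,\delta}\approx\|\cdot\|_{a,\delta}$, with constants depending on $t$.
\item[(c)] There is a complex linear map $\ell=(\ell_1,\dots,\ell_\nu)$, depending on $(a,\delta)$, such that
\[
\max_j|\ell_j(v)|\le\|v\|_{a,\delta}\le\nu\max_j|\ell_j(v)|
\]
and $\Re\ell_j(w-a)\le1$ whenever $\rho(w)\le\rho(a)+\delta$. The function $|\det\ell|$ is subanalytic in $(a,\delta)$.
\item[(d)] If $a\in\Sigma$, then $S(a,\delta)\approx\delta^{-1}\vol P(a,\delta)\approx\delta^{-1}|\det\ell|^{-2}$. Also $S(a,\delta')\gtrsim(\delta'/\delta)S(a,\delta)$ for $\delta'\ge\delta$.
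\end{enumerate}
\end{lemma}

\begin{proof}
(a) By compactness there is $M$ such that, for $a$ near $0$ and unit $v$, some derivative of $\xi\mapsto\rho(a+\xi v)$ at $0$ of order between $1$ and $M$ is bounded away from zero. Convexity gives $\rho(a+v)-\rho(a)\ge\rho(a)-\rho(a-v)$. Hence, for small $s$,
\[
\max_{|\xi|\le s}\rho(a+\xi v)-\rho(a)\approx\sum_{1\le i+j\le M}|\partial_v^i\dbar_v^j\rho(a)|\,s^{i+j}.
\]
This gives the first assertion and the last inclusion. The rest follows from convexity.

(b) By (a), we may enlarge $\delta$ and assume that $b=a+u/2$ with $u\in P(a,\delta)$. Then $|\rho(b)-\rho(a)|\le\delta/2$. Apply convexity to
\[
b+\tfrac12\xi v=\tfrac12(a+u)+\tfrac12(a+\xi v),\qquad a+\tfrac23\xi v=\tfrac23(b+\xi v)+\tfrac13(a-u).
\]
We get $P(a,\delta)\subset3P(b,\delta)$ and $P(b,\delta)\subset2P(a,\delta)$.

(c) Let $\mathcal L$ be the compact set of linear forms $l$ with $\Re l(w-a)\le1$ on $\{w\in V\mid\rho(w)\le\rho(a)+\delta\}$. By separation, $\|v\|_{a,\delta}=\max_{l\in\mathcal L}|l(v)|$. Choose $\ell_1,\dots,\ell_\nu\in\mathcal L$ maximizing $|\det\ell|$. By Cramer's rule, each $l\in\mathcal L$ is a combination of the $\ell_j$ with coefficients of modulus at most $1$.

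(d) Fix a vector $e$ with $d\rho(e)\ge1$ near $0$, and let $\Sigma'=R(a,\delta)\cap\{\rho=0\}$. By (a), the set $\Sigma'+[-\delta,\delta]e$ contains a fixed small dilate of $R(a,\delta)$ and lies in a fixed large one. This proves the first assertion. Next, $P(a,\delta)$ is convex and balanced, contains a ball of radius $\approx\delta$, and lies in $\{|\partial\rho_a(v)|\le\delta\}$. Its volume is therefore comparable to $\delta^2$ times the volume of $P(a,\delta)\cap\ker\partial\rho_a$, and the latter increases with $\delta$.
\end{proof}

Fix $c$ and a small $\tau$, and write $\delta(a)=\delta_{c,\tau}(a)$.

\begin{lemma}\label{lm:delta}
There are an integer $m$ and constants $C_t'$, independent of $\theta$, such that for $a,b\in\Sigma$,
\begin{gather}
c_\theta\tau^{m-1}\le\delta(a)\lesssim\tau+|a-F(c)|,\label{eq:size}\\
\delta(b)\le C'_t(\delta(a)+d)\quad\text{if }R_t(a,d)\cap R_t(b,d)\ne\emptyset.\label{eq:slow}
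\end{gather}
\end{lemma}

\begin{proof}
Since $F$ is finite, each coordinate $z_j$ satisfies a monic equation, of degree $\mu$ say, whose coefficients are holomorphic functions of $F$. The box $R(a,\delta)$ has diameter $O(\delta^{1/M})$. On its preimage, $z_j$ therefore lies in a union of $\mu$ discs of radius $O(\delta^{1/(M\mu)})$. This gives the lower bound with $m=M\mu+1$. The upper bound holds because $R(a,\delta)$ contains a ball of radius $\approx\delta$ about $a$.

For \eqref{eq:slow}, let $D=2\delta(a)+d$. The box $R(a,D)$ is wide, and by Lemma~\ref{lm:box} it lies in $R(b,CD)$. The latter is thus wide too.
\end{proof}

We now replace preimages of boxes by algebraic sets. Given a center $c'$, a box $R(w,d)$ with $d\ge\tau^m$, and a constant $A>0$, put
\[
\zeta=(z-c')/\tau,\qquad G(\zeta)=\big(\zeta,\ A\,\ell(F_m(z)-w)\big),\qquad \Pi_t=\{|G|<t\}.
\]
Here $\ell$ belongs to $(w,d)$ and $F_m$ is the Taylor polynomial of $F$ at $c'$ of degree $m$. Since $\|\ell\|\lesssim1/d$, replacing $F_m$ by $F$ changes $G$ by $O(\tau)$ for bounded $\zeta$. Regarding $\Pi_t$ as a subset of $X$, we have for small $\tau$
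\begin{equation}\label{eq:model}
\begin{aligned}
\Pi_1&\supset B(c',\tau/2)\cap F^{-1}\big(R_{1/(2A\nu)}(w,d)\big),\\
\Pi_2&\subset B(c',2\tau)\cap F^{-1}\big(R_{3\nu/A}(w,d)\big).
\end{aligned}
\end{equation}
When $d=-\rho(w)$ and $A=6\nu$, we speak of an \emph{interior polyhedron}. In that case $d/2\le-r\le3d/2$ on $\Pi_2$, so $\Pi_2\subset\Omega$.

\section{Polynomial polyhedra of bounded degree}\label{sec:poly}

In this section $G(\zeta)=(\zeta,\Phi(\zeta))$, where $\Phi\colon\C^n\to\C^\nu$ is any polynomial map of degree at most $m$, and $\Pi_t=\{|G|<t\}$. The constants do not depend on the coefficients of $\Phi$.

\begin{lemma}\label{lm:dof}
For each $\eta>0$ there are $L$ and $C_\eta$ with the following property. If $v,\dbar v\in L^2(\Pi_2)$ and $v$ is orthogonal in $L^2(\Pi_1)$ to the holomorphic polynomials of degree at most $L$, then
\[
\|v\|^2_{\Pi_1}\le\eta\|v\|^2_{\Pi_2}+C_\eta\|\dbar v\|^2_{\Pi_2}.
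\]
\end{lemma}

\begin{proof}
Let $\chi$ be a fixed cut-off function of $|G|$, equal to $1$ on $\Pi_{3/2}$ and compactly supported in $\Pi_2$. Let $\varphi=j\log(1+|G|^2)$ with $j\ge1$, and $\Theta=i\partial\dbar\varphi$. On $\Pi_2$ we have $\Theta\gtrsim i\partial\dbar|G|^2\ge i\partial\dbar|\zeta|^2$, and so $|\dbar\chi|_\Theta\lesssim1$. By \eqref{eq:L2}, there is $u$ on $\C^n$ with $\dbar u=\dbar(\chi v)$ and
\[
\int_{\C^n}|u|^2e^{-\varphi}\lesssim3^{-j}\|v\|^2_{\Pi_2}+\|\dbar v\|_{\Pi_2}^2,
\]
uniformly in $j$. The entire function $\chi v-u$ lies in $L^2(e^{-\varphi})$, so it is a polynomial of degree at most $L=jm$. Hence $\|v\|_{\Pi_1}\le\|u\|_{\Pi_1}$. Since $e^\varphi\le2^j$ on $\Pi_1$, it suffices to take $j$ large.
\end{proof}

For a set $J$ of $q$ indices, let $\zeta_J\colon\C^n\to\C^q$ be the coordinate projection. A \emph{$\kappa$-chart} is a holomorphic map $\gamma$ from the unit ball of $\C^n$ into $\Pi_2$ such that
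\[
(\zeta_J,G')\circ\gamma(s)=\text{const}+\kappa s
\]
for some $J$ and some choice $G'$ of $n-q$ further components of $G$.

\begin{lemma}\label{lm:dich}
\begin{enumerate}
\item[(a)] For each $\Lambda$ there is $\kappa(\Lambda)>0$ such that every $G$ admits either a $\kappa(\Lambda)$-chart or a smooth plurisubharmonic function $\psi$ with $0\le\psi\le1$ on $\{|\zeta|\le2\}$ and $\mu_q(\psi)\ge\Lambda$ on $\Pi_1$.
\item[(b)] For each $\eta>0$ there is $\kappa>0$ such that $G$ admits a $\kappa$-chart whenever some $\zeta_J(\Pi_1)$ has measure at least $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
If either statement fails, there is a sequence $G_j$ of counterexamples without $(1/j)$-charts. The graphs $Y_j=G_j(\C^n)$ have degree at most $m^n$. By compactness of the Chow variety, we may assume that they converge locally in the Hausdorff sense to an algebraic set $Y$, which is empty or of pure dimension $n$.

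Suppose first that some $\zeta_J$ has rank $q$ on $Y$ at a regular point $y$ with $|y|<3/2$. Add $n-q$ coordinates to get a projection $\pi\colon\C^{n+\nu}\to\C^n$ that is locally biholomorphic on $Y$ at $y$. Choose a product of balls $B'\times B''\subset\{|x|<2\}$ centered at $y$, with $\pi$ the projection to $B'$, such that $Y$ misses $\overline{B'}\times bB''$. For large $j$, the set $Y_j\cap(B'\times B'')$ is a nonempty proper branched covering of $B'$.

The critical values of $\pi\circ G_j$ lie in the zero set of a nonzero polynomial of bounded degree. Normalizing its supremum on $\frac12B'$, we see that it has no zeros on some ball in $B'$ whose radius is independent of $j$. A section of the covering over this ball gives a $\kappa$-chart with fixed $\kappa$, a contradiction.

Therefore every $\zeta_J$ has rank less than $q$ on each component of $Y$ that meets $K=Y\cap\{|x|\le1\}$. So there are nonconstant polynomials $p_J$ on $\C^q$ vanishing on $\zeta_J(K)$. For large $j$, the set $\zeta_J(\{|G_j|<1\})$ lies in any given neighborhood of $\{p_J=0\}$. Its measure tends to zero, which proves (b).

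For (a), let $\phi_s$ be a standard radial mollifier at scale $s$ on $\C^q$, and put
\[
\psi_J=|\log s|^{-1}\,(\log|p_J|)*\phi_s.
\]
These plurisubharmonic functions are locally bounded, uniformly as $s\to0$. By Lelong's lower bound for the area of a hypersurface, $\Delta\psi_J\gtrsim s^{-2}|\log s|^{-1}$ on $\{p_J=0\}$. On each $q$-plane in $\C^n$, some $\zeta_J$ has all its singular values at least $\binom nq^{-1/2}$. Hence the trace of the hessian of $\sum_J\psi_J\circ\zeta_J$ on every $q$-plane tends to infinity as $s\to0$, uniformly on $K$.

Fix a small $s$. An affine function of this sum has values in $[0,1]$ on $\{|\zeta|\le2\}$ and has $\mu_q>\Lambda$ on $K$. It serves as $\psi$ for all large $j$, a contradiction.
\end{proof}

\section{Counting the eigenvalues}\label{sec:count}

\subsection{Boundary estimates}\label{sec:bdry}
Fix $c$ and a small $\tau$. Let $d(a)=\delta(a)/K$, where $K$ is a large constant. By \eqref{eq:slow}, if $K\ge2C'_t$, then
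\begin{equation}\label{eq:whitney}
R_t(a,d(a))\cap R_t(b,d(b))\ne\emptyset\quad\Longrightarrow\quad d(b)\le2C'_t\,d(a).
\end{equation}
Choose a maximal family of points $a_i\in\Sigma$ for which the boxes $R(a_i,d_i)$, $d_i=d(a_i)$, are disjoint. It is finite by \eqref{eq:size}. By \eqref{eq:whitney} with $t=1$ and Lemma~\ref{lm:box}, there is $t_0\ge1$, independent of $K$, such that every $R(a,d(a))$ lies in some $R_{t_0}(a_i,d_i)$ with $d_i\approx d(a)$. Lemma~\ref{lm:box}(d) then gives
\begin{equation}\label{eq:number}
I(c,\tau)\lesssim\#\{a_i\}.
\end{equation}

Let $b_0=\nu\log(2+t_0)$ and $t_1=\max\{6\nu^2t_0,\ \nu(2+e^{b_0+2})\}$. We fix $K\ge2\max(C'_1,C'_{t_1})$ so large that $R_{t_1}(a,\delta/K)\subset R(a,\delta/2)$. By \eqref{eq:whitney} and comparison of volumes, the boxes $R_{t_1}(a_i,d_i)$ have bounded overlap. None of these constants depends on $\theta$. Put
\[
Y_c=\Omega\cap B(c,\tau/2)\cap\bigcup_iF^{-1}\big(R_{t_0}(a_i,d_i)\big).
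\]

\begin{proposition}\label{prop:bdry}
If $\theta\le\kappa(\Lambda)$, then for $v$ in the domain of $Q_k$ supported in $B(c,\tau)$,
\[
\int_{Y_c}|v|^2\,dV\lesssim\Lambda^{-1}\tau^2\widetilde Q_k(v).
\]
The constant is independent of $\Lambda$ and $\theta$.
\end{proposition}

\begin{proof}
Form the polyhedron with center $c$, box $R(a_i,d_i)$ and $A=1/(2\nu t_0)$. By \eqref{eq:model}, a $\kappa(\Lambda)$-chart would make $R(a_i,\delta(a_i)/2)$ wide, which it is not. Lemma~\ref{lm:dich}(a) therefore gives a plurisubharmonic $\psi_i$ on $B(c,2\tau)$, with $0\le\psi_i\le1$, such that in the $z$-coordinates
\[
\mu_q(\psi_i)\ge\Lambda\tau^{-2}\quad\text{on }B(c,\tau/2)\cap F^{-1}\big(R_{t_0}(a_i,d_i)\big).
\]
With $\ell$ belonging to $(a_i,d_i)$, define
\[
g_i=b_0+1-\sum_{j=1}^\nu\log|2-\ell_j(F-a_i)|.
\]
On $\overline\Omega$ we have $\Re\ell_j(F-a_i)\le1$, so $g_i$ is pluriharmonic and each logarithm is nonnegative. It follows that $g_i\ge1$ where $F\in R_{t_0}(a_i,d_i)$, and $g_i\le-1$ where $F\notin R_{t_1}(a_i,d_i)$.

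Let $\Xi$ be smooth, convex and nondecreasing, with $\Xi=0$ on $(-\infty,0]$ and $\Xi'(1)=1$. Set
\begin{equation}\label{eq:weight}
u=\sum_i\Xi(g_i+\psi_i).
\end{equation}
Each term is plurisubharmonic, is uniformly bounded, and vanishes unless $F\in R_{t_1}(a_i,d_i)$. Thus $0\le u\lesssim1$, and $\mu_q(u)\ge\Lambda\tau^{-2}$ on $Y_c$. Now apply \eqref{eq:basic}.
\end{proof}

\subsection{Interior estimates}

\begin{lemma}\label{lm:cover}
The set $Z=(\Omega\cap B(c,\tau/2))\setminus Y_c$ is covered by $O(I(c,\tau))$ interior polyhedra $\Pi_1$ with center $c$, whose enlargements $\Pi_2$ have bounded overlap.
\end{lemma}

\begin{proof}
For $\rho(w)<0$, abbreviate $R_t(w)=R_t(w,-\rho(w))$. If $R_{1/2}(w)$ and $R_{1/2}(w')$ meet, then $\rho(w)\approx\rho(w')$ and the two norms are comparable. Fix a small $t'$ and take a maximal family $w_j\in F(Z)$ with the $R_{t'}(w_j)$ disjoint. Then the boxes $R_{1/(12\nu^2)}(w_j)$ cover $F(Z)$, and the $R_{1/2}(w_j)$ have bounded overlap. In view of \eqref{eq:model}, it remains to count the $w_j$.

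Write $w=a-he$ with $a\in\Sigma$ and $h\approx-\rho(w)$, where $e$ is as in the proof of Lemma~\ref{lm:box}. If $w\in F(Z)$, then $w\notin R(a,d(a))$, so $h\gtrsim\delta(a)$. In particular $-\rho(w)\ge\tau^m$, as \eqref{eq:model} requires. By \eqref{eq:slow}, the bound $h\gtrsim\delta(a)$ persists on each $R_{t'}(w_j)$. On these boxes, Lemma~\ref{lm:box} gives
\[
\vol R_1(w)\approx hS(a,h)\gtrsim h^2S(a,\delta(a))/\delta(a).
\]
Each $R_{t'}(w_j)$ has mass $\approx1$ for the measure $dV(w)/\vol R_1(w)$. Hence
\[
\#\{w_j\}\lesssim\int_\Sigma\frac{\delta(a)}{S(a,\delta(a))}\int_{h\gtrsim\delta(a)}\frac{dh}{h^2}\,d\sigma(a)\lesssim I(c,\tau).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:upper}
If $\theta$ is small, there is $c_1>0$ such that $N_k(\lambda)\lesssim W(c_1\lambda^{-1/2})$ for all large $\lambda\ge k+1$.
\end{proposition}

\begin{proof}
Let $\tau=c_1\lambda^{-1/2}$. Take a maximal separated set in $b\Omega$, with spacing a small multiple of $\tau$. Move each point by at most this spacing to a point $c$ at which $I(\cdot,\tau)$ does not exceed its local average. The balls $B(c,\tau/2)$ cover a collar of width $\approx\tau$, the $B(c,2\tau)$ have bounded overlap, and $\sum_cI(c,\tau)\lesssim W(\tau)$.

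Cover the rest of $\Omega$ by $O(\tau^{-2n})$ balls of radius $\approx\tau$ whose doubles lie in $\Omega$ and have bounded overlap. These are polyhedra with $\Phi=0$. Together with those of Lemma~\ref{lm:cover}, we have $O(W(\tau))$ polyhedra covering $\Omega\setminus\bigcup Y_c$.

On each polyhedron, impose the orthogonality conditions of Lemma~\ref{lm:dof} on the coefficients of $v$. This defines a subspace of the domain of $Q_k$ of codimension at most $C_\eta W(\tau)$. Let $\chi_c$ be a standard cut-off supported in $B(c,\tau)$ and equal to $1$ on $B(c,\tau/2)$. Then
\[
\sum_c\widetilde Q_k(\chi_cv)\lesssim\widetilde Q_k(v)+\tau^{-2}\|v\|^2.
\]
Apply Proposition~\ref{prop:bdry} to each $\chi_cv$ and Lemma~\ref{lm:dof} to each polyhedron. Summing and using \eqref{eq:basic}, we get for $v$ in the subspace
\[
\|v\|^2\le C(\eta+\Lambda^{-1})\|v\|^2+C'_\eta\tau^2\widetilde Q_k(v).
\]
Choose $\eta$ and $\Lambda$ with $C(\eta+\Lambda^{-1})\le1/2$, and require $\theta\le\kappa(\Lambda)$. If $c_1$ is small, then $Q_k(v)\ge2\lambda\|v\|^2$ on the subspace. The min-max principle finishes the proof.
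\end{proof}

\subsection{Construction of test forms}

\begin{lemma}\label{lm:chart}
Let $R(a,\delta)$, $a\in\Sigma$, be wide for $(c,\tau)$, with $\delta\lesssim\tau$. Then there is an interior polyhedron that admits a $\kappa$-chart and satisfies
\[
\Pi_2\subset B(c,t\tau)\cap F^{-1}(R_t(a,\delta)),\qquad -r\approx\delta\ \text{ on }\Pi_2.
\]
Here $t$ and $\kappa$ do not depend on $a$, $\delta$, $c$, $\tau$.
\end{lemma}

\begin{proof}
Fix a vector $e'\in\C^n$ with $dr(e')\ge1$ near $\overline U$, and translate $B(c,2\tau)\cap F^{-1}(R(a,\delta))$ by $-2\delta e'$. On the translate we have $-r\approx\delta$. The values of $F$ have moved by $O(\delta)$, so they lie in a fixed dilate of $R(a,\delta)$. By Lemma~\ref{lm:box}(b) and \eqref{eq:model}, the translate is covered by boundedly many interior polyhedra $\Pi_1$ with the displayed properties. One of its projections still contains a ball of radius $\theta\tau$. So Lemma~\ref{lm:dich}(b) applies to one of these polyhedra, with $\eta\approx\theta^{2q}$.
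\end{proof}

\begin{proposition}\label{prop:lower}
There is $C_1$ such that $N_k(C_1\tau^{-2})\gtrsim W(\tau)$ for all small $\tau$ with $k\tau^2\le1$.
\end{proposition}

The proof bounds the distance to $\ker\dbar$ from below by local quantities, in the spirit of Luecking's work on Hankel operators \cite{Lu}.

\begin{proof}
Fix $c$, and let $a_i$ be the points of Section~\ref{sec:bdry}, with $\delta_i=\delta(a_i)$.

\emph{Step 1: charts.} Suppose that $\delta_i\ge\tau$. The wide box $R(a_i,2\delta_i)$ comes within $O(\tau)$ of $F(c)$. So $R(a_i,d_i)$ lies in a fixed dilate of $R(F(c),\delta_i)$ and has comparable volume. There are thus $O(1)$ such indices in each dyadic range of $\delta_i$, and $O(|\log\tau|)$ in all. We discard them.

For each remaining $i$, apply Lemma~\ref{lm:chart} to $R(a_i,2\delta_i)$ to get a polyhedron $\Pi^i_2$ and a chart $\gamma_i$. If $z\in\Pi_2^i$, then $\delta_i\approx|r(z)|$ and $R(a_i,d_i)$ lies in a fixed dilate of $R(F(z),|r(z)|)$. Comparing volumes again, we see that the $\Pi^i_2$ have bounded overlap. Keep the charts with the most frequent index set, say $J=\{1,\dots,q\}$. By \eqref{eq:number}, their number $M_c$ satisfies
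\begin{equation}\label{eq:Mc}
I(c,\tau)\lesssim M_c+|\log\tau|.
\end{equation}

In the next two steps we use the coordinate $\zeta=(z-c)/\tau$. It differs from the coordinates of the polyhedra by translations. Let $D=\Omega\cap B(c,2t\tau)$, and for $h$ in the Bergman space $A^2(D)$ put
\[
e_i(h)=h(\gamma_i(0))\det\gamma_i'(0).
\]

\emph{Step 2: there is a subspace $\mathcal H_c\subset A^2(D)$ of dimension $\gtrsim M_c$ on which $\|h\|^2\lesssim\sum_i|e_i(h)|^2$.} The mean value inequality and bounded overlap show that the map $(e_i)\colon A^2(D)\to\C^{M_c}$ has bounded norm. It suffices to prove $\|e_i\|\gtrsim1$ for every $i$. Indeed, the squares of the $M_c$ singular values then have sum $\gtrsim M_c$, so a fixed proportion of them is bounded below.

Let $w$ and $\ell$ be the data of $\Pi_2^i$, and let
\[
H=\Big(\zeta,\ \frac1{2-\ell_1(F-w)},\ \dots,\ \frac1{2-\ell_\nu(F-w)}\Big).
\]
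By Lemma~\ref{lm:box}(c), $H$ is holomorphic and uniformly bounded on $D$. On $\Pi_2^i$ we have $|\ell_j(F-w)|\le1/2$, so $G$ is a Lipschitz holomorphic function of $H$ up to a holomorphic error $O(\tau)$. The definition of a chart and the Cauchy estimates give
\[
|H(\gamma_i(s))-H(\gamma_i(s'))|\gtrsim|s-s'|\qquad(|s|,|s'|\le3/4).
\]
Let $\chi(s)\ge0$ be a radial cut-off, equal to $1$ for $|s|\le1/4$ and supported in $|s|\le1/2$. Define $h_0$ by $h_0\circ\gamma_i=\chi/\det\gamma_i'$, and extend it by zero. Take
\[
\varphi=n\log|H-H(\gamma_i(0))|^2+|H|^2,\qquad\Theta=i\partial\dbar|H|^2.
\]
Then $\int_D|\dbar h_0|^2_\Theta e^{-\varphi}\lesssim1$. Solve $\dbar u=\dbar h_0$ by \eqref{eq:L2}. Since $\varphi$ is bounded above, $\|u\|\lesssim1$. Since $e^{-\varphi}$ is not integrable at $\gamma_i(0)$, the function $u$ vanishes there. Thus $h=h_0-u$ has $e_i(h)=1$ and $\|h\|\lesssim1$.

\emph{Step 3: test forms.} Let $\chi_c$ be a cut-off equal to $1$ on $B(c,t\tau)$ and compactly supported in $B(c,2t\tau)$. For $h\in\mathcal H_c$, define the $(0,q-1)$-form
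\[
u_h=\chi_c\,h\,\bar\zeta_1\,d\bar\zeta_2\wedge\dots\wedge d\bar\zeta_q.
\]
Then $\|\dbar u_h\|\lesssim\|h\|$, and $\dbar u_h=h\,d\bar\zeta_J$ on each $\Pi_2^i$. Let $f$ be any square integrable $\dbar$-closed $(0,q-1)$-form on $D$. Put
\[
\omega_i=\gamma_i^*\big((u_h-f)\wedge d\zeta_1\wedge\dots\wedge d\zeta_n\big),\qquad \phi=\chi(s)\,d\bar s_{q+1}\wedge\dots\wedge d\bar s_n.
\]
We have $\gamma_i^*d\bar\zeta_J=\kappa^q\,d\bar s_1\wedge\dots\wedge d\bar s_q$. The mean value property and Stokes' theorem give
\[
|e_i(h)|\approx\Big|\int\dbar\omega_i\wedge\phi\Big|=\Big|\int\omega_i\wedge\dbar\phi\Big|\lesssim\|u_h-f\|_{\Pi_2^i}.
\]
In the last step we used that $\gamma_i'$ is bounded on the support of $\chi$, and that the factor $\det\gamma_i'$ in $\omega_i$ accounts for the change of variables. Summing over $i$ and using Step 2, we obtain $\|h\|\lesssim\|u_h-f\|_D$. In particular, $u_h$ is $\dbar$-closed only if $h=0$.

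\emph{Step 4: conclusion.} Choose centers $c\in b\Omega$ such that the balls $B(c,2t\tau)$ are disjoint and
\[
\sum_cI(c,\tau)\gtrsim W(\tau)-\tau^{-2n}.
\]
To do so, take in each piece of a partition at scale $\tau$ a point where $I$ is at least its average. Split these points into boundedly many well separated families, and keep the best family.

Regard the $u_h$ as forms with values in $E^k$, using the local frames. By Step 3, the sums $u=\sum_cu_{h_c}$ with $h_c\in\mathcal H_c$ satisfy, in the original metrics,
\[
\|\dbar u\|\lesssim\tau^{-1}\operatorname{dist}(u,\ker\dbar).
\]
Their projections to $(\ker\dbar)^\perp$ form a space of dimension $\gtrsim\sum M_c$. The restriction of $\dbar^*\dbar$ to $(\ker\dbar)^\perp$ is unitarily equivalent to the restriction of the Laplacian on $(0,q)$-forms to the closure of the range of $\dbar$. Hence $N_k(C_1\tau^{-2})\gtrsim\sum M_c$.

Cut-off forms supported in disjoint interior balls of radius $\tau$ also give $N_k(C_1\tau^{-2})\gtrsim\tau^{-2n}$. The logarithmic terms in \eqref{eq:Mc} add up to $O(\tau^{1-2n}|\log\tau|)$, and the proposition follows.
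\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:formula}]
By its definition, $\delta_{c,\tau}(a)$ is subanalytic in $(c,\tau,a)$. By Lemma~\ref{lm:box}(c) and (d), the integrand in $W$ is comparable to a subanalytic function. It is bounded for fixed $\tau$ by \eqref{eq:size}. So \eqref{eq:CLR} gives
\[
W(\tau)\approx\tau^{-2\alpha}|\log\tau|^\beta
\]
with $\alpha\ge n$ rational and $\beta\ge0$ an integer. In particular, multiplying $\tau$ by a constant changes $W$ by a bounded factor. Propositions~\ref{prop:upper} and~\ref{prop:lower} now yield both theorems. The exponents depend only on $\Omega$ and $q$, because $W$ involves neither $E$ nor the metrics.
\end{proof}

\subsection{The order of subellipticity}
We use two theorems of Catlin, for $(0,1)$-forms near a boundary point $p$ of a smooth pseudoconvex domain. The order of subellipticity does not depend on the metric \cite{Sw}, so we work in coordinates.
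\begin{enumerate}
\item[(S)] \cite{C87} Suppose that for each small $\delta$ there is a smooth plurisubharmonic $u_\delta$ on the part of $\overline\Omega$ in a fixed neighborhood of $p$, with $|u_\delta|\lesssim1$ and $\mu_1(u_\delta)\gtrsim\delta^{-2\varepsilon}$ where $-\delta<r\le0$. Then a subelliptic estimate of order $\varepsilon$ holds at $p$.
\item[(N)] \cite{C83,CD} Suppose that for a sequence $\tau\to0$ there are holomorphic maps $g_\tau$ of $\{|\xi|<\tau\}$ into $\C^n$ with $g_\tau(0)\to p$, $|g_\tau'|\lesssim1\lesssim|g_\tau'(0)|$ and $|r\circ g_\tau|\lesssim\tau^{1/\varepsilon}$. Then no subelliptic estimate of order greater than $\varepsilon$ holds at $p$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:sub}]
The function $T$ is subanalytic, and $\delta\lesssim T(\delta)\lesssim\delta^{1/(m-1)}$ by \eqref{eq:size}. Thus $T(\delta)\approx\delta^{\varepsilon_0}$ for a rational $\varepsilon_0\in[1/(m-1),1]$.

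For each small $\delta$ there is a box $R(a,\delta)$ that is wide for some $(c,\tau)$ with $\tau\approx\delta^{\varepsilon_0}$. Let $\gamma$ be the chart of Lemma~\ref{lm:chart} and $c'$ the center of its polyhedron. A subsequence of the discs
\[
\xi\mapsto c'+\tau\gamma(\xi/(2\tau),0,\dots,0),\qquad|\xi|<\tau,
\]
satisfies (N) with $\varepsilon=\varepsilon_0$. This proves necessity.

For sufficiency, take a maximal disjoint family of boxes $R(a_i,\delta)$ with $a_i\in\Sigma$. Choose $t_0$ and $t_1$ as in Section~\ref{sec:bdry}, and $K'$ with $R_{6\nu^2t_1}(a,\delta)\subset R(a,K'\delta)$. Let $\tau=C'\delta^{\varepsilon_0}$. If $C'$ is large, then no $R(a,K'\delta)$ is wide for any $(c,\tau)$, and the sets $F^{-1}(R_{t_1}(a_i,\delta))$ lie within distance $\tau/8$ of $b\Omega$. Also $\delta\ge\tau^m$ when $\delta$ is small.

Near a given $p\in b\Omega\cap U$, choose points $c_j\in b\Omega$ and standard cut-offs $\chi_j$ supported in $B(c_j,\tau/2)$, with bounded overlap and with $\sum\chi_j^2\ge1$ within distance $\tau/8$ of $b\Omega$. Let $\theta\le\kappa(\Lambda)$. Lemma~\ref{lm:dich}(a), applied with $A=1/(2\nu t_1)$, gives functions $0\le\psi_{ij}\le1$ with
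\[
\mu_1(\psi_{ij})\ge\Lambda\tau^{-2}\quad\text{on }B(c_j,\tau/2)\cap F^{-1}(R_{t_1}(a_i,\delta)).
\]
By the Schwarz inequality,
\[
i\partial\dbar(\chi_j^2e^{\psi_{ij}})\ge e^{\psi_{ij}}\big(\chi_j^2\,i\partial\dbar\psi_{ij}-C\tau^{-2}\,i\partial\dbar|z|^2\big),
\]
with $C$ independent of $\Lambda$. Let $\psi_i$ be a fixed multiple of $\sum_j\chi_j^2e^{\psi_{ij}}$ with values in $[0,1]$. If $\Lambda$ is a sufficiently large constant, then $\mu_1(\psi_i)\gtrsim\tau^{-2}$ on $F^{-1}(R_{t_1}(a_i,\delta))$ near $p$.

Now define $u$ by \eqref{eq:weight}, with $d_i=\delta$. Each $\psi_i$ is plurisubharmonic on the support of the corresponding term, so $u$ is plurisubharmonic and uniformly bounded. Moreover, $\mu_1(u)\gtrsim\delta^{-2\varepsilon_0}$ on the union of the sets $F^{-1}(R_{t_0}(a_i,\delta))$. Near $p$, this union contains a boundary strip of width $\approx\delta$. By (S), a subelliptic estimate of order $\varepsilon_0$ holds at $p$.
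\end{proof}

\end{document}
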